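\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\newcommand{\T}{\mathcal T}
\newcommand{\m}{\mathfrak m}
\newcommand{\A}{\mathbf A}
\newcommand{\K}{\mathcal K}
\newcommand{\ve}{\varepsilon}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]

\begin{document}
\title{On the optimal non-logarithmic conditions for the continuity of solutions of quasilinear parabolic equations with generalized Orlicz growth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine how far the logarithmic condition can be relaxed before bounded solutions of
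$$u_t-\dv\big(|\nabla u|^{P(x,t)-2}\nabla u\big)=0,\qquad x\in\mathbb R^n,\ n\ge2,$$
lose continuity. Near a point where $P$ has the value $p_0$, the critical constant in Zhikov's condition $\osc P\le L\ln\ln\frac1r/\ln\frac1r$ is
$$L_*=\frac{(p_0-2)(p_0-n)_+}{p_0}.$$
Solutions are continuous if $L<L_*$, while for $L>L_*$ a discontinuity can form in finite time from smooth data. This happens even for $p_0>n$, where all stationary solutions are H\"older continuous. For $p_0\le n$ the correct scale is $\ln\ln\ln\frac1r/\ln\frac1r$. We also find the critical logarithmic exponent for degenerate double-phase equations. The continuity results hold for general equations with generalized Orlicz growth.
\end{abstract}

\section{Introduction and main results}

Let $\Omega\subset\mathbb R^n$, $n\ge2$, be a bounded domain and $\Omega_T=\Omega\times(0,T)$. The subject of this paper is the equation
\begin{equation}\label{eq}
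u_t-\dv\A(z,\nabla u)=0,\qquad z=(x,t)\in\Omega_T,
\end{equation}
where $\A$ is a Carath\'eodory field with
\begin{equation}\label{str}
\A(z,\xi)\cdot\xi\ge K_1G(z,|\xi|),\qquad|\A(z,\xi)|\le K_2\,g(z,|\xi|),\qquad G(z,s):=s\,g(z,s).
\end{equation}
Fix $z_0=(x_0,t_0)$ and put $Q_r=B_r(x_0)\times(t_0-r,t_0)$. Near $z_0$ we impose two conditions on $g$.
\begin{itemize}
\item[(g$_1$)] There are $1<p<q$ and $K_3\ge1$ such that $K_3^{-1}\le g(z,1)\le K_3$ and
$$(s'/s)^{p-1}\le g(z,s')/g(z,s)\le(s'/s)^{q-1}\qquad\text{for }0<s\le s'.$$
\item[(g$_2$)] There are a non-increasing function $\tau(r)\ge3$ and a non-decreasing function $\lambda(r)\in(0,1]$ such that, for small $r$,
$$g(z,s)\le\tau(r)\,g(z',s)\qquad\text{for }z,z'\in Q_r,\quad1\le s\le\lambda(r)/r.$$
\end{itemize}
The logarithmic case is that of constant $\tau$ and $\lambda$.

\begin{remark}\label{r1}
The first model is
\begin{equation}\label{px}
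u_t-\dv\big(|\nabla u|^{P(x,t)-2}\nabla u\big)=0.
\end{equation}
If $\osc_{Q_r}P\le\ln\tau(r)/\ln\frac1r$, then (g$_2$) holds with $\lambda=1$. If $P\to p_0>1$ at $z_0$, then (g$_1$) holds near $z_0$ with $p,q$ as close to $p_0$ as we wish.
\end{remark}

\begin{remark}\label{r2}
The second model is the double-phase equation
\begin{equation}\label{dp}
u_t-\dv\big(|\nabla u|^{p-2}\nabla u+a(x,t)|\nabla u|^{q-2}\nabla u\big)=0,\qquad a\ge0,
\end{equation}
with
\begin{equation}\label{osca}
\osc_{Q_r}a\le C\big(r\ln^\kappa\tfrac1r\big)^{q-p},\qquad\kappa\ge0.
\end{equation}
Here (g$_2$) holds with constant $\tau$ and $\lambda=\ln^{-\kappa}\frac1r$. It also holds with $\lambda=1$ and $\tau=C'\ln^{\kappa(q-p)}\frac1r$.
\end{remark}

In the logarithmic case, continuity is known for \eqref{px} from \cite{AZ} and for \eqref{dp} from \cite{BS,KMS}. Zhikov \cite{Zh} discovered that smooth functions remain dense in the variable exponent Sobolev space under the weaker modulus
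\begin{equation}\label{Z}
\osc_{Q_r}P\le L\,\frac{\ln\ln\frac1r}{\ln\frac1r}
\end{equation}
if $L$ is small. The general continuity theorems require much more. In the elliptic case \cite{AK,AS} they replace $\ln\ln\frac1r$ by $\ln\ln\ln\frac1r$; special exponents with Zhikov's modulus are treated in \cite{SY}. For \eqref{eq}, Skrypnik and Voitovych \cite{SV1} proved continuity, under additional assumptions on $g$, when $\lambda=1$ and
\begin{equation}\label{exp}
\int_0\exp\big(-\gamma\tau^\beta(r)\big)\frac{dr}r=\infty.
\end{equation}
For \eqref{px} this is again a triple logarithm. In \cite{SV2} they set out to improve \eqref{exp}. Assuming that $\tau$ is constant and that $g(z_0,s)/s$ is monotone for large $s$, they obtained the condition $\int_0\lambda(r)\,dr/r=\infty$. It covers $\kappa\le1$ in \eqref{osca}, but for \eqref{px} it gives only the logarithmic condition. A related Harnack inequality is proved in \cite{SSY}. The counterexamples known to us, such as those in \cite{BDS1,BDS2}, are stationary. By Morrey's embedding, such examples cannot be discontinuous when $p>n$.

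Our purpose is to find out how far these conditions can be improved. We use the following notion of solution.

\begin{definition}\label{def}
A function $u\in L^\infty(\Omega_T)\cap C_{\rm loc}(0,T;L^2_{\rm loc}(\Omega))$ with $G(\cdot,|\nabla u|)\in L^1_{\rm loc}(\Omega_T)$ is a \emph{bounded weak solution} of \eqref{eq} if, for every $S\in C^2(\mathbb R)$,
\begin{equation}\label{ren}
\partial_tS(u)-\dv\big(S'(u)\A(z,\nabla u)\big)+S''(u)\A(z,\nabla u)\cdot\nabla u=0\quad\text{in }\mathcal D'(\Omega_T).
\end{equation}
It is \emph{continuous at $z_0$} if its essential oscillation on $Q_r$ tends to zero as $r\to0$.
\end{definition}

For $S(u)=u$, \eqref{ren} is the equation itself. For other $S$ it is the chain rule, which follows by Steklov averaging when $\nabla u\in L^q_{\rm loc}$. So the solutions considered in \cite{SV2} are included. Set
$$L_*(p)=\frac{(p-2)(p-n)_+}{p}.$$

\begin{theorem}\label{T1}
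Let $1<p_0<\infty$.
\begin{itemize}
\item[(i)] Suppose that $p_0>n$, that $P\to p_0$ at $z_0$, and that \eqref{Z} holds for small $r$ with $L<L_*(p_0)$. Then every bounded weak solution of \eqref{px} is continuous at $z_0$.
\item[(ii)] The same conclusion holds for any $p_0$ if $P\to p_0$ at $z_0$ and $\osc_{Q_r}P\le L_0\ln\ln\ln\frac1r/\ln\frac1r$, where $L_0=L_0(n,p_0)>0$.
\item[(iii)] There are a cylinder $B_1\times(t_1,1)$ with $t_1<0$, a constant $C$, and a continuous exponent $P\ge p_0$, smooth except at $z_0=(0,0)$, such that $P(z_0)=p_0$ and, for small $r$,
\begin{equation}\label{mod}
\osc_{Q_r}P\le\varpi(r):=\frac{L_*(p_0)\ln\ln\frac1r+C\ln\ln\ln\frac1r}{\ln\frac1r},
\end{equation}
and such that \eqref{px} has a bounded weak solution with smooth initial and boundary data which is not continuous at $z_0$. It satisfies
\begin{equation}\label{jump}
\pm u(x,0)\ge3/4\quad\text{for a.a. }x=(x',x_n)\in B_1\text{ with }\pm x_n>4|x'|.
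\end{equation}
Moreover, $|P(x,t)-P(\tilde x,\tilde t)|\le\varpi(|x-\tilde x|+|t-\tilde t|^{1/p_0})$ for all pairs of sufficiently close points.
\end{itemize}
\end{theorem}

Thus $L_*(p_0)$ is the exact threshold in \eqref{Z} for all $n\ge2$ and $p_0>1$. If $p_0\le n$, no $L>0$ is admissible, and by (ii) and (iii) the triple logarithm is the correct scale.

\begin{theorem}\label{T2}
Let $2\le p<q$ and
$$\kappa_*=\max\Big\{1,\ \frac{(q-2)(p-n)}{p\,(q-p)}\Big\}.$$
If \eqref{osca} holds with $\kappa<\kappa_*$ or with $\kappa=1$, then every bounded weak solution of \eqref{dp} is continuous at $z_0$. For every $\kappa>\kappa_*$ there is a continuous coefficient $a$, smooth except at $z_0=(0,0)$ and satisfying \eqref{osca}, for which \eqref{dp} has a bounded weak solution with smooth data that is not continuous at $z_0$ and satisfies \eqref{jump}.
\end{theorem}

So the range $\kappa\le1$ of \cite{SV2} is optimal precisely when $(q-2)(p-n)\le p(q-p)$. For general equations we prove the following.

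\begin{theorem}\label{T3}
Assume \eqref{str}, {\rm(g$_1$)} and {\rm(g$_2$)}. A bounded weak solution of \eqref{eq} is continuous at $z_0$ in each of the following cases:
\begin{itemize}
\item[(i)] $p>n$, $\lambda=1$ and
$\displaystyle\int_0\tau(r)^{-1/L_*(p)}\big(\ln\tau(r)\big)^{-\frac{p+q}{p-2}}\,\frac{dr}r=\infty$;
\item[(ii)] $\displaystyle\int_0\frac{\lambda(r)}{\ln(e/\lambda(r))}\exp\big(-\gamma\tau^\beta(r)\big)\frac{dr}r=\infty$, where $\gamma,\beta>0$ depend only on $n,p,q,K_1,K_2$.
\end{itemize}
\end{theorem}

\begin{remark}
By Theorem \ref{T1}(iii), the exponent $1/L_*(p)$ in (i) cannot be lowered, and for $p\le n$ the exponential in \eqref{exp} cannot be replaced by any power of $\tau$. No monotonicity of $g(z_0,s)/s$ is assumed. We do not decide the endpoints $L=L_*>0$ and $\kappa=\kappa_*>1$, nor the best constant in Theorem \ref{T1}(ii). The discontinuous solutions satisfy Definition \ref{def} in the whole cylinder; we make no claim about higher integrability of their gradients near $z_0$.
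\end{remark}

Section \ref{S2} reduces the continuity statements to a De Giorgi type class, and Section \ref{S3} contains the auxiliary estimates. These develop DiBenedetto's intrinsic scaling \cite{DB}; Lemma \ref{L3} is a quantitative variant of the differential inequality argument of Chen and DiBenedetto \cite[Chap.~IV]{DB}. Sections \ref{S4} and \ref{S5} treat $p>n$ and arbitrary $p$. The main new construction is in Section \ref{S6}. It is similar in spirit to the squeezing by a divergence-free drift in \cite{SVZ}. Our equations have no drift, and its role is played by thin conducting layers, handled by the classical two-scale expansion \cite{BLP}.

\section{Parabolic $\mathcal B_g$ classes}\label{S2}

\begin{definition}
A function $u$ with the regularity required in Definition \ref{def} belongs to $\mathcal B_g(\Omega_T)$ if there is $c_1>0$ with the following property. For every $f=(u-k)_\pm$ and every Lipschitz $\zeta(x)$ with $0\le\zeta\le1$ and compact support in $\Omega$, the function $t\mapsto\int f^2\zeta^qdx$ is locally absolutely continuous and
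\begin{equation}\label{B}
\frac d{dt}\int f^2\zeta^q\,dx+\frac1{c_1}\int G(z,|\nabla f|)\zeta^q\,dx\le c_1\int G(z,f|\nabla\zeta|)\,dx.
\end{equation}
\end{definition}

\begin{theorem}\label{T21}
The continuity assertions of Theorems \ref{T1}--\ref{T3} hold for all $u\in\mathcal B_g(\Omega_T)$.
\end{theorem}

Bounded weak solutions belong to this class. Indeed, by approximation we may take $S(u)=f^2$ in \eqref{ren} and test with $\zeta^q$. The term containing $\nabla\zeta$ is estimated by
$$g(z,s)s'\le\ve G(z,s)+\ve^{1-q}G(z,s'),\qquad s=|\nabla f|,\quad s'=f|\nabla\zeta|/\zeta,\quad0<\ve<1,$$
and by $\zeta^qG(z,s')\le G(z,f|\nabla\zeta|)$. This gives \eqref{B} with $c_1=c_1(q,K_1,K_2)$.

From now on $z_0=(0,0)$. The letter $\gamma$ denotes positive constants that depend only on $n,p,q,c_1$, unless stated otherwise, and may change from line to line. Suprema, infima and oscillations of $u$ are essential ones.

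\section{Auxiliary material and integral estimates}\label{S3}

\subsection{Local energy estimates}

Let $v=\pm u+{\rm const}$ be non-negative in $B_\rho\times I$, where $I$ is an interval. Suppose that $G^-\le G(z,\cdot)\le G^+$ there, where $G^\pm(s)/s$ obey the power bounds in (g$_1$). Let $k>0$ and $\tau\ge3$ satisfy
\begin{equation}\label{cmp}
G^+(k/\rho)\le\tau G^-(k/\rho),\qquad\text{and put}\qquad\T=\T(k,\rho)=\frac{k^2}{G^+(k/\rho)}.
\end{equation}
Dividing $k$ and $\rho$ by the same number $j$ preserves \eqref{cmp} and divides $\T$ by $j^2$.

Let $k'\le k$ and $F=(k'-v)_+/k$. Since $G(z,sk/\rho)\ge(s^p-1)G^-(k/\rho)$, inequality \eqref{B} in the variables $x/\rho$, $t/\T$ gives
\begin{equation}\label{E}
\frac d{dt}\int F^2\zeta^q+\frac1{\gamma\tau}\int|\nabla F|^p\zeta^q\le\gamma(1+\|\nabla\zeta\|_\infty)^q\,\big|\{F>0\}\cap\supp\zeta\big|.
\end{equation}
Let $\m$ be the probability measure proportional to $(1-|x|/\rho)_+^q\,dx$. Taking $k'=k$ and $y(t)=\int F^2d\m$, we get, in the original time variable,
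\begin{equation}\label{Em}
\T y'+\frac1{\gamma\tau}\int|\rho\nabla F|^p\,d\m\le\gamma.
\end{equation}
At any point of a segment, $1-|x|/\rho$ is at least the product of its values at the endpoints. Hence the usual proof of Poincar\'e's inequality gives
\begin{equation}\label{P}
\iint|h(x)-h(\tilde x)|\,d\m\,d\m\le\gamma\int|\rho\nabla h|\,d\m.
\end{equation}

\subsection{De Giorgi type lemmas}

\begin{lemma}\label{L1}
Let $I=(t_1,t_1+\theta\T)$ with $0<\theta\le1$. If
$|\{v(\cdot,t)<k\}\cap B_\rho|\le\gamma^{-1}(\theta/\tau)^n|B_\rho|$ for $t\in I$, then $v\ge k/2$ in $B_{\rho/2}\times(t_1+\theta\T/2,t_1+\theta\T)$.
\end{lemma}
\begin{proof}
Use the scaled variables, with $t_1=0$. Put $\rho_j=(1+2^{-j})/2$, and let $\theta Y_j$ be the measure of the set $\{v<\rho_jk\}$ in $B_{\rho_j}\times(\theta-\rho_j\theta,\theta)$. Take $k'=\rho_jk$ and standard cut-off functions in \eqref{E}. On the time interval of index $j+1$, the function $\tilde F=F\zeta^q$ satisfies
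$$\sup_t\int\tilde F^2\le\gamma2^{\gamma j}Y_j,\qquad\iint|\nabla\tilde F|^p\le\gamma2^{\gamma j}\tau Y_j.$$
The embedding $\iint\tilde F^{p(n+2)/n}\le\gamma(\sup_t\int\tilde F^2)^{p/n}\iint|\nabla\tilde F|^p$ \cite[Chap.~I]{DB} yields $Y_{j+1}\le\gamma2^{\gamma j}(\tau/\theta)Y_j^{1+p/n}$. So $Y_j\to0$ if $Y_0\le\gamma^{-1}(\theta/\tau)^{n/p}$.
\end{proof}

\begin{lemma}\label{L2}
There is $\theta_0=\gamma^{-1}(\ln\tau)^{-q-2}\le1/4$ with the following property. Let $I=(t_1,t_1+\theta\T)$ with $0<\theta\le\theta_0$. If
$$|\{v(\cdot,t_1)<k\}\cap B_\rho|\le\gamma^{-1}(\theta/\tau)^{n+1}|B_\rho|,$$
then $v\ge k/4$ in $B_{\rho/4}\times(t_1+\theta\T/2,t_1+\theta\T)$. If $v(\cdot,t_1)\ge k$ in $B_\rho$, then $v\ge k/4$ in all of $B_{\rho/4}\times I$.
\end{lemma}
\begin{proof}
Let $J=\lceil\gamma_1\ln\tau\rceil\ge n$ and $\rho_i=1-i/(2J)$ for $0\le i\le J$. In the scaled variables put $Y_i=\sup_t|\{v<\rho_ik\}\cap B_{\rho_i}|$, and let $Y_*$ be the measure of $\{v<k\}\cap B_1$ at the initial time. Integration of \eqref{E} gives
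$$Y_{i+1}\le4J^2Y_*+\gamma J^{q+2}\theta Y_i\le4J^2Y_*+\frac\theta{2\theta_0}Y_i,$$
provided $\theta_0\le(2\gamma J^{q+2})^{-1}$. Hence $Y_J\le8J^2Y_*+2^{-J}(\theta/\theta_0)^n|B_1|$. For large $\gamma_1$, Lemma \ref{L1} applies with $k/2$, $\rho/2$, $4\theta$. For the last assertion, use the first one with $2^{-i}\theta$, $i\ge0$.
\end{proof}

\begin{lemma}\label{L3}
For $H\ge2$ there is $N=\gamma(H\tau)^\gamma\ge3$ with the following property. Let $I$ have right endpoint $t_1$. Suppose that all levels $k'\in[e^{-N}k,k]$ satisfy \eqref{cmp} and $\T(k',\rho)\le H|I|$, and that
$$\m\{v(\cdot,t)<k\}\le1-1/H\qquad\text{for }t\in I.$$
Then, for one of these levels $k_*$,
$$v\ge e^{-N}k\quad\text{in}\quad B_{\rho/4}\times\big(t_1-\tfrac18\min\{|I|,\T(k_*,\rho)\},\ t_1\big).$$
\end{lemma}
\begin{proof}
Let $\nu=\gamma^{-1}(H\tau)^{-n}\le1/H$. For a level $k'$ put $F=(1-v/k')_+$, $y=\int F^2d\m$ and $M(t)=\m\{v<k'\}\ge y(t)$. We claim that there is $\delta=\gamma^{-1}(H\tau)^{-\gamma}\le\nu/8$ such that, for a.a. $t\in I$,
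\begin{equation}\label{claim}
y\ge\nu/2\ \text{ and }\ y'\ge-4/|I|\qquad\Longrightarrow\qquad y\le M-2\delta.
\end{equation}
Put $e=\m\{0<F\le1/2\}$, so that $M-y\ge3e/4$. If $\m\{F>1/2\}<\nu/4$, then $e\ge\nu/4$. Otherwise apply \eqref{P} to $\min\{F,1/2\}$. Using $\m\{F=0\}\ge\nu$, H\"older's inequality and \eqref{Em}, we get $\nu^2/4\le\gamma(H\tau)^{1/p}e^{1-1/p}$. This proves \eqref{claim}.

Suppose that $M\le b$ on $(t',t_1)$, where $b>\nu$. By \eqref{claim}, $y'<-4/|I|$ at almost all such times at which $y>b-2\delta$. Hence $y\le b-2\delta$ for $t\ge t'+\delta|I|/2$. For these $t$,
$$\m\{v<\delta k'/2\}\le y+\delta\le b-\delta.$$
Start from $k'=k$, $b=1-1/H$ and repeat. After at most $1/\delta$ steps we reach a level $k_*\ge(\delta/2)^{1/\delta}k$ with $\m\{v<k_*\}\le\nu$ on the upper half of $I$. Now apply Lemma \ref{L1} with $k_*/2$, $\rho/2$ and $\theta=\min\{1,2|I|/\T(k_*,\rho)\}\ge1/H$. It remains to choose $N$ with $e^{-N}\le(\delta/2)^{1/\delta}/4$.
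\end{proof}

\subsection{Iteration}

Let $G_r^+(s)$ and $G_r^-(s)$ be the supremum and the infimum of $G(\cdot,s)$ over $Q_r$, and put $T_r=1/G_r^-(1/r)$. By (g$_1$), $T_r\le K_3r^p$, and $T_{r'}\le(r'/r)T_r$ for $r'\le r$.

\begin{lemma}\label{L4}
Let $\omega_*>0$, $A\ge1$ and $c=\min\{1,p-1\}/(2A)$. Let $\ve(r)\in(0,1/2]$ be non-decreasing, with
$$\int_0\frac{\ve(r)}{\ln(1/\ve(r))}\frac{dr}r=\infty.$$
With $\ve=\ve(r)$ put $Q^{\rm out}_r=B_r\times(-\ve^{-A}T_r,0)$ and $Q^{\rm in}_r=B_{\ve^Ar}\times(-\ve^AT_r,0)$. Suppose that for all small $r$ with $\ve(r)\ge r^c$,
\begin{equation}\label{red}
\osc_{Q_r^{\rm out}}u\ge\omega_*\qquad\Longrightarrow\qquad\osc_{Q_r^{\rm in}}u\le\osc_{Q_r^{\rm out}}u-\ve(r).
\end{equation}
Then $\lim_{r\to0}\osc_{Q_r}u\le\omega_*$.
\end{lemma}
\begin{proof}
Take $r_0$ small. Let $r_{j+1}$ be the largest number $r=2^{-i}r_j$ with $r\le\ve(r)^{1/c}r_j$. It exists, since otherwise the integral would converge. Put $\ve_j=\ve(r_j)$. Then $\ve_{j+1}\ge r_{j+1}^c$, and $Q^{\rm out}_{r_{j+1}}\subset Q^{\rm in}_{r_j}$ because $1/c\ge2A$. By maximality, $\ve(r)\le\min\{\ve_j,(2r/r_j)^c\}$ on $(r_{j+1},r_j)$. So the integral over this interval is at most $\gamma(c)\ve_j$, and $\sum\ve_j=\infty$. As $u$ is bounded, \eqref{red} forces $\osc u<\omega_*$ on some $Q_{r_j}^{\rm out}$.
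\end{proof}

When verifying \eqref{red} we may use that $\ve\ge r$ and $Q_r^{\rm out}\subset Q_r$. We write
$$v_+=\sup_{Q_r^{\rm out}}u-u,\qquad v_-=u-\inf_{Q_r^{\rm out}}u,\qquad v_++v_-\ge\omega_*.$$
It suffices to show that one of $v_\pm$ is at least $\ve$ in $Q_r^{\rm in}$. Since $\omega_*$ is arbitrary, continuity follows.

\section{Continuity in the case $p>n$}\label{S4}

In this section $p>n\ge2$, $\lambda=1$, and constants may also depend on $\omega_*$ and $\sup|u|$. Write $\tau=\tau(r)$ and $T_*=T_r/\tau$, so that $T_*G_r^+(1/r)\le1$.

Apply \eqref{B} to $f=v_-$ on $B_r\times(-T_*,0)$. This gives $\int_{-T_*}^0\int_{B_{r/2}}G(z,|\nabla u|)\le\gamma r^n$. Since $G(z,s)\ge((rs)^p-1)/T_r$, there is $t_1\in(-T_*,-T_*/2)$ with
$$\int_{B_{r/2}}|\nabla u(x,t_1)|^p\,dx\le\gamma\tau r^{n-p}.$$
By Morrey's inequality, $\osc_{B_\ell}u(\cdot,t_1)\le\gamma\tau^{1/p}(\ell/r)^{1-n/p}$. Therefore one of the functions $v=v_\pm$ satisfies
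\begin{equation}\label{slice}
v(\cdot,t_1)\ge\omega_*/4\quad\text{in }B_\ell,\qquad\ell=\gamma^{-1}r\,\tau^{-1/(p-n)}.
\end{equation}
We may assume $\ell/r\le\min\{1,\omega_*\}/4$.

\begin{proof}[Proof of Theorem \ref{T3}(i) and Theorem \ref{T1}(i)]
Define $k$ by $k^{p-2}=\theta_0(\ell/r)^p$, that is,
$$k=\gamma^{-1}\tau^{-1/L_*(p)}(\ln\tau)^{-\frac{q+2}{p-2}},$$
and put $\ve=k/4$. Then $k\le\ell/r\le\omega_*/4$ and $1\le k/\ell\le1/r$. So \eqref{cmp} holds with $\rho=\ell$ and $G^\pm=G_r^\pm$. Moreover
$$\frac{T_*}{\T(k,\ell)}=\frac{T_*G_r^+(k/\ell)}{k^2}\le k^{p-2}\Big(\frac r\ell\Big)^p=\theta_0.$$
By \eqref{slice} and Lemma \ref{L2}, $v\ge\ve$ in $B_{\ell/4}\times(-T_*/2,0)$. This cylinder contains $Q_r^{\rm in}$ if $A$ is a large constant. Since $\ln(1/\ve)\le\gamma\ln\tau$, Lemma \ref{L4} proves Theorem \ref{T3}(i).

For Theorem \ref{T1}(i), use Remark \ref{r1} with $\tau=\ln^L\frac1r$ (we may assume $L>0$), and choose $p\in(n,p_0)$ with $L<L_*(p)$.
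\end{proof}

\begin{proof}[Proof of continuity in Theorem \ref{T2} for $1<\kappa<\kappa_*$]
Here $\kappa_*>1$, which is equivalent to $n(q-2)<p(p-2)$ and implies $p>n$. If the limit of $a$ at $z_0$ is positive, then (g$_2$) holds with constant $\tau$ and Theorem \ref{T3}(i) applies. So let the limit be zero. Then $T_r=r^p$, and we take $\tau=C'\ln^{\kappa(q-p)}\frac1r$.

In $B_\ell\times(-T_*,0)\subset Q_\ell$ we may use $G^-(s)=s^p$ and $G^+(s)=s^p+\gamma\tau\ell^{q-p}s^q$. For $k\le1$, \eqref{cmp} holds with $\gamma\tau$ in place of $\tau$, and
$$T_*/\T(k,\ell)\le\gamma\big(\tau^{\frac n{p-n}}k^{p-2}+\tau^{\frac p{p-n}}k^{q-2}\big).$$
Take $k=1/\ln\frac1r$. The assumption $\kappa<\kappa_*$ says that $\kappa(q-p)p/(p-n)<q-2$. It follows that $\kappa(q-p)n/(p-n)<p-2$. So the right-hand side decays like a power of $k$, and is less than $\theta_0$ for small $r$. Lemmas \ref{L2} and \ref{L4} with $\ve=k/4$ finish the proof.
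\end{proof}

\section{Continuity for arbitrary exponents}\label{S5}

We prove Theorem \ref{T3}(ii). Write $\tau=\tau(r)$, $k_0=\lambda(r)\min\{1,\omega_*/2\}$ and $\T(k)=k^2/G_r^+(k/r)$. Take $H=(\gamma\tau)^\gamma$ with $\gamma$ large, let $N$ be given by Lemma \ref{L3}, and put $\ve=e^{-3N}k_0/32$. All levels in $[\ve,k_0]$ satisfy \eqref{cmp} with $\rho=r$, and
\begin{equation}\label{times}
\ve^2T_r/\tau\le\T(k)\le\ve^{-q}T_r.
\end{equation}
The sets $\{v_+<k_0\}$ and $\{v_-<k_0\}$ are disjoint. Choose $k_1,k_2$ with
$$\T_1:=\T(k_1)=\max_{[e^{-N}k_0,\,k_0]}\T,\qquad\T_2:=\T(k_2)=\max_{[e^{-3N}k_0,\,k_0]}\T.$$

\subsection{The first alternative: $\T_2\le\sqrt H\,\T_1$}
Let $I=(-\T_1/\gamma,0)$. At the left endpoint of $I$, one of $v=v_\pm$ has $\m\{v<k_1\}\le1/2$. By \eqref{Em} at the level $k_1$, $y\le5/8$ on $I$ if $\gamma$ is large. Hence $\m\{v<k_1/8\}\le40/49$ on $I$. Lemma \ref{L3} applies with $k=k_1/8$. It gives $v\ge\ve$ in $B_{r/4}\times(-\T(k_*)/\gamma,0)$ for some $k_*\in[\ve,k_0]$.

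\subsection{The second alternative: $\T_2>\sqrt H\,\T_1$}
Now $k_2<e^{-N}k_0$. Let $I=(-3\T_1,-2\T_1)$. If $\m\{v_+<k_0\}\le1-1/H$ throughout $I$, Lemma \ref{L3} gives $v_+\ge e^{-N}k_0$ in $B_{r/4}$ at some time in $I$. Otherwise $\m\{v_-<k_0\}<1/H$ at some time in $I$. Then Lemma \ref{L2}, with $k_0/2$, $r/2$ and $\theta=\theta_0$, gives $v_-\ge k_0/8$ in $B_{r/8}$ at some time in $(-3\T_1,-\T_1)$.

In both cases one of $v=v_\pm$ is at least $k_2/8$ in $B_{r/8}$ at some time in $(-3\T_1,-\T_1)$. For large $H$ we have $3\T_1\le\theta_0\T_2/64=\theta_0\T(k_2/8,r/8)$. By the last part of Lemma \ref{L2}, $v\ge k_2/32\ge\ve$ in $B_{r/32}\times(-\T_1,0)$.

\medskip
By \eqref{times}, both alternatives give \eqref{red} with a constant $A$. Since $N\le\gamma\tau^\beta$, Lemma \ref{L4} proves Theorem \ref{T3}(ii).

Theorem \ref{T1}(ii) follows with $\tau=(\ln\ln\frac1r)^{L_0}$ and $L_0\beta<1$. The case $\kappa\le1$ of Theorem \ref{T2} follows with constant $\tau$ and $\lambda=1/\ln\frac1r$. The proof of Theorem \ref{T21} is complete.

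\section{Discontinuous solutions}\label{S6}

The solution will be odd in $x_n$, and close to $\pm1$ in two regions whose tips meet at time $0$. We construct a supersolution $w$ lying above $1-u$ in the upper region. Nested conducting layers intercept the flux that would reach the tip, and carry it to larger distances, where it is absorbed.

In this section $p=p_0$ in the case of Theorem \ref{T1}. Put $d=\min\{p,n\}$ and fix $0\le\alpha\le(p-2)_+$. We use a new time $\sigma\ge\sigma_1$, with $\sigma_1$ large, and set
$$\Theta=\sigma^\alpha,\qquad t=-\int_\sigma^\infty\Theta e^{-p\sigma}\,d\sigma,\qquad y=e^\sigma x,\qquad D=\partial_\sigma+y\cdot\nabla_y.$$
Until Section \ref{S64}, $\nabla=\nabla_y$. The inequality $w_t\ge\dv_x(\K|\nabla_xw|^{p-2}\nabla_xw)$ becomes
\begin{equation}\label{super}
Dw\ge\Theta\dv\big(\K|\nabla w|^{p-2}\nabla w\big).
\end{equation}
We also put
$$N=\ln\sigma,\qquad E=N^{2p},\qquad\epsilon=\frac1{\sigma N^2},\qquad\delta=\Big(\frac\epsilon{EN^7}\Big)^{\max\{1,\frac1{p-1}\}},\qquad b=\frac18+\int_{\sigma_1}^\sigma\epsilon\,d\sigma\le\frac14.$$
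Since $\alpha\le(p-2)_+$,
\begin{equation}\label{del}
\delta+\Theta\delta^{p-1}\le2\epsilon/(EN^7).
\end{equation}

\subsection{The profile}

For $y=(y',y_n)$ define
$$s=\sqrt{1+|y'|^2},\qquad\Lambda=1+\ln s,\qquad\zeta=s(2-1/\Lambda),\qquad\rho=2-y_n/\zeta.$$
Let $\Phi(\rho)=e^{1-1/\rho}$ for $\rho>0$ and $\Phi(\rho)=0$ for $\rho\le0$. Put $W=\Phi(\rho(y))$, and for $\rho>0$ put $m=1+\Theta\Phi^{p-2}$. Where $0<\rho<3/2$ we have
$$s/2\le y_n\le4s,\qquad|\nabla\rho|\asymp1/s,\qquad|\nabla^j\rho|+|\nabla^j\Lambda|\le\gamma_js^{-j}\quad(j\ge1).$$
Since $y'\cdot\nabla\zeta-\zeta=s/\Lambda^2-\zeta'(s)/s$ and $\zeta'(s)\le2$, for $0<\rho\le1$ we get
$$y\cdot\nabla\rho=(2-\rho)\frac{y'\cdot\nabla\zeta-\zeta}\zeta\ge\frac1{2\Lambda^2}-\frac4{s^2}\ge\frac1{4\Lambda^2}-\gamma s^{-d}.$$
Also $\Phi'=\Phi/\rho^2$, and $|\Delta_pW|\le\gamma\rho^{-2p}\Phi^{p-1}s^{-p}$, where $\Delta_p$ is the $p$-Laplacian. Therefore
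\begin{equation}\label{base}
y\cdot\nabla W-\Theta\Delta_pW\ge\frac\Phi{4\Lambda^2}-\gamma\rho^{-2p}\Phi\,m\,s^{-d},\qquad0<\rho\le1.
\end{equation}

Next we define a field tangent to the level sets of $\rho$:
$$X=s^{1-d}\Lambda\,y',\qquad V=\zeta^{-1}\big(X,\ (2-\rho)X\cdot\nabla\zeta\big).$$
Direct differentiation gives $V\cdot\nabla\rho=0$ and $\dv V=\zeta^{-1}\dv_{y'}X$. As $d\le n$,
$$\dv_{y'}X=s^{1-d}\big\{\Lambda[n-1-(d-1)(1-s^{-2})]+1-s^{-2}\big\}\ge s^{1-d}.$$
Thus
\begin{equation}\label{V}
\dv V\ge s^{-d}/2,\qquad|V|\le\gamma\Lambda s^{1-d}.
\end{equation}
Let $\Pi_\rho$ be the orthogonal projection onto $(\nabla\rho)^\perp$. By axial symmetry $V$ is parallel to $\Pi_\rho\nabla\Lambda$. Computing $|V|^2/(V\cdot\nabla\Lambda)$, we find
$$V=\beta_*\Pi_\rho\nabla\Lambda,\qquad\beta_*=\zeta^{-1}s^{3-d}\Lambda\big(1+(2-\rho)^2|\nabla\zeta|^2\big)\asymp\Lambda s^{2-d}.$$

\subsection{An anisotropic supersolution}

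Define the sets
$$Z=\{\Phi>\delta/8,\ \rho<3/2,\ s^d<8EN^9m\},\qquad Z'=\{\Phi\ge\delta,\ \rho\le1,\ s^d\le EN^9m\}.$$
Choose $\chi_1,\chi_2$, with values in $[0,1]$, as products of fixed smooth functions of $\Phi/\delta$, $\rho$ and $s^d/(EN^9m)$. We require that $\chi_2=1$ near $Z'$, that $\chi_1=1$ near $\supp\chi_2$, and that $\supp\chi_1\subset Z$. We also require all positive powers of $\chi_1,\chi_2$ to be smooth. In $Z$,
\begin{equation}\label{inZ}
\rho^{-1}+\Lambda\le\gamma N,\qquad|\nabla\ln\Phi|+|\nabla\ln m|+|\nabla\chi_i|\le\gamma N^2/s.
\end{equation}
Let $\varphi=\rho+N^{-4}\Lambda$ and $e=\nabla\varphi/|\nabla\varphi|$, and let $\Pi_\varphi$ be the projection onto $e^\perp$. In $Z$ put
$$\mu_\perp=|\nabla W|^{p-2}+\chi_1E\Theta^{-1}m\rho^2s^{2-d},\qquad\mu_\parallel=\mu_\perp+\chi_2EN^7\Theta^{-1}m\rho^2\beta_*,$$
$$\mathcal F=\mu_\perp(\nabla W\cdot e)e+\mu_\parallel\Pi_\varphi\nabla W.$$
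Outside $Z$ put $\mathcal F=|\nabla W|^{p-2}\nabla W$. This is a smooth field, also across $\rho=0$. Note that $1\le\mu_\parallel/\mu_\perp\le\gamma N^8$.

\begin{lemma}\label{L5}
$\mathcal R:=\epsilon+y\cdot\nabla W-\Theta\dv\mathcal F\ge\epsilon/2$ in $\{\rho\le1\}$.
\end{lemma}
\begin{proof}
For $\rho\le0$ we have $\mathcal R=\epsilon$. If $0<\Phi\le\delta/8$, use \eqref{base}. The function $\rho^{-2p}\Phi m$ increases for small $\rho$, so here it is at most $\gamma E(\delta+\Theta\delta^{p-1})$, and \eqref{del} gives the claim.

Let $\Phi>\delta/8$, so that $\rho^{-2p}\le\gamma E$. Since $\Pi_\varphi\nabla\rho=-N^{-4}\Pi_\varphi\nabla\Lambda$,
$$\Theta\mathcal F=\Theta|\nabla W|^{p-2}\nabla W+\chi_1E\Phi ms^{2-d}\nabla\rho-\chi_2EN^3\Phi m\,(V+V'),$$
where $V'=\beta_*(\Pi_\varphi-\Pi_\rho)\nabla\Lambda$. In $Z$ we have $|V'|+s|\nabla V'|\le\gamma N^{-3}s^{1-d}$. By \eqref{inZ}, the divergences of the terms containing $\nabla\rho$ and $V'$ are bounded in absolute value by $\gamma EN^2\Phi ms^{-d}$.

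The factor $\Phi m$ depends on $y$ only through $\rho$, and $V\cdot\nabla\rho=0$. So $\dv(\chi_2\Phi mV)=\Phi m\dv(\chi_2V)$. By \eqref{V} and \eqref{inZ}, $\dv(\chi_2V)$ is at least $s^{-d}/2$ in $Z'$ and at least $-\gamma N^3s^{-d}$ elsewhere. Together with \eqref{base}, this gives
$$\mathcal R\ge\epsilon+E\Phi ms^{-d}\big(N^3/2-\gamma N^2\big)\ge\epsilon\quad\text{in }Z',$$
$$\mathcal R\ge\epsilon+\Phi\Big(\frac1{4\Lambda^2}-\gamma EN^6ms^{-d}\Big)\quad\text{outside }Z'.$$
Outside $Z'$ there are two possibilities. If $\Phi<\delta$, the negative term is at most $\epsilon/2$ by \eqref{del}. If $s^d>EN^9m$, note that $\Lambda^2s^{-d}$ decreases for large $s$, and that $\Lambda\le\gamma N$ when $s^d=EN^9m$. Hence $EN^6m\Lambda^2s^{-d}\le\gamma/N$, and the bracket is positive.
\end{proof}

\subsection{Replacing the anisotropy by layers}

\begin{lemma}\label{L6}
There are smooth functions $w$ and $\K\ge1$ that satisfy \eqref{super} in $\{\rho\le1\}$ and have the following properties. Outside $\supp\chi_1$, $w=b+W$ and $\K=1$. Everywhere, $|w-b-W|\le1/16$. In $Z$, with $H=\Theta\Phi^{p-2}$,
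\begin{equation}\label{Kb}
N^{-\gamma}\Phi/s\le|\nabla w|\le N^\gamma\Phi/s,\qquad\K\le N^\gamma\max\{H^{(p-d)/d},H^{-1}\},
\end{equation}
and the first derivatives of $\K$ and $\nabla w$ in $(y,\sigma)$ are bounded by $\sigma^\gamma$. All positive powers of $\K-1$ are smooth.
\end{lemma}
\begin{proof}
Introduce a $2\pi$-periodic variable $\theta$, and denote its average by $\langle\cdot\rangle$. In $Z$ put
$$k=\sqrt{1-(\mu_\perp/\mu_\parallel)^2},\qquad\mu=\frac{\mu_\perp}{1+k\cos\theta},\qquad w_1=k\sin\theta\,\frac{\nabla W\cdot\nabla\varphi}{|\nabla\varphi|^2}.$$
The function $k$ is $\sqrt{\chi_2}$ times a smooth function, $1-k\ge N^{-16}/\gamma$, and $\langle\mu\rangle=\mu_\parallel$. Let
$$\xi_0=\nabla W+\partial_\theta w_1\nabla\varphi,\qquad F_0=\mu\xi_0=\mu_\perp(\nabla W\cdot e)e+\mu\,\Pi_\varphi\nabla W.$$
Then $F_0\cdot\nabla\varphi$ does not depend on $\theta$, $\langle F_0\rangle=\mathcal F$, and $(1-k)|\nabla W|\le|\xi_0|\le2|\nabla W|$.

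Let $h=\sigma^{-B}$, with a constant $B$ chosen below, and $\psi=hD(\varphi/h)=D\varphi+B\varphi/\sigma$. Define a periodic $w_2$ with zero average by
\begin{equation}\label{w2}
\Theta\,\partial_\theta(F_1\cdot\nabla\varphi)=\psi\,\partial_\theta w_1-\Theta\dv_y(F_0-\mathcal F),\qquad F_1=\mu(\nabla_yw_1+\partial_\theta w_2\nabla\varphi).
\end{equation}
This is possible: the right-hand side has zero average, and the constant of integration in $F_1\cdot\nabla\varphi$ is fixed by $\langle\partial_\theta w_2\rangle=0$. Both $w_1$ and $w_2$ vanish outside $\supp\chi_2$. Set
$$w=b+W+hw_1+h^2w_2,\qquad\theta=\varphi/h.$$

In $Z$, the quantities $|y|$, $1/|\nabla W|$, $1/|\nabla\varphi|$, $1/\mu$ are bounded by $\sigma^\gamma$. So are the functions $\mu,\varphi,\psi,w_1,w_2$ of $(y,\sigma,\theta)$ and their derivatives up to any fixed order. Here $\gamma$ does not depend on $B$, provided $\sigma_1\ge B$. After the substitution $\theta=\varphi/h$,
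$$\mu\nabla w=F_0+hF_1+h^2\mu\nabla_yw_2,\qquad\dv=\dv_y+h^{-1}\nabla\varphi\cdot\partial_\theta,$$
$$Dw=\epsilon+y\cdot\nabla W+\psi\,\partial_\theta w_1+O(h\sigma^\gamma).$$
The term of order $h^{-1}$ in the divergence vanishes, and \eqref{w2} gives
$$Dw-\Theta\dv(\mu\nabla w)=\mathcal R+O(h\sigma^\gamma),\qquad\nabla w=\xi_0+O(h\sigma^\gamma).$$
Fix $B$ so large that the first error is at most $\epsilon/4$, the second is at most $|\xi_0|/2$, and $|w-b-W|\le1/16$. Put $\K=\mu|\nabla w|^{2-p}$ in $Z$ and $\K=1$ elsewhere. Then \eqref{super} follows from Lemma \ref{L5}. The bounds on $|\nabla w|$ and on the derivatives follow from the estimates above.

It remains to bound $\K$. Since $|\nabla W|\asymp\Phi/(\rho^2s)$,
$$\K_0:=\mu_\perp|\nabla W|^{2-p}=1+\chi_1\K_1,\qquad\K_1\asymp E\rho^{2p-2}s^{p-d}(1+H^{-1})\ge N^2/\gamma,$$
with $\K_1$ smooth. Outside $\supp\chi_2$ we have $\K=\K_0$. On $\supp\chi_2$ we have $\chi_1=1$ and
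$$\K\asymp\frac{|F_0|}{|\xi_0|^{p-1}}\ge\frac{\mu_\perp|\nabla W\cdot e|}{(2|\nabla W|)^{p-1}}\ge\frac{\K_0}\gamma,$$
so $\K\ge2$ there. This proves $\K\ge1$ and the smoothness of the powers of $\K-1$. Finally, $\K\le N^\gamma\K_0$ and $s^d\le N^\gamma(1+H)$ in $Z$, which gives \eqref{Kb}.
\end{proof}

\subsection{The coefficients}\label{S64}

Return to the variables $(x,t)$, and let $t_1<0$ correspond to $\sigma_1$. In $Z$,
\begin{equation}\label{logs}
\ln\frac1{|x|}=\sigma+O(N),\qquad\ln|\nabla_xw|=\sigma+O(N),\qquad|\nabla_xw|\ge N^{-\gamma}\frac\Phi{|x|}.
\end{equation}
We define $P$ and $a$ in $Z$ below, and put $P=p$, $a=0$ in the rest of $\{x_n\ge0\}$, including all $t\ge0$. We extend them evenly in $x_n$. The time slices of $Z$ shrink to the origin as $t\uparrow0$, so both functions are smooth except at $(0,0)$.

\emph{Variable exponent.} Take $\alpha=d(p-2)_+/p$ and
$$P=p+\frac{\ln\K}{\ln|\nabla_xw|}.$$
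Then $|\nabla_xw|^{P-2}=\K|\nabla_xw|^{p-2}$, so $w$ is a supersolution of \eqref{px} in $\{\rho<1\}$. If $p\ge2$, then $N^{-\gamma}\sigma^{\alpha-p+2}\le H\le\gamma\sigma^\alpha$ in $Z$, and
$$\alpha(p-d)/d=p-2-\alpha=L_*(p).$$
If $p<2$, then $d=p$ and $H\ge1/\gamma$. In both cases \eqref{Kb} gives $\K\le N^\gamma\sigma^{L_*(p)}$. By \eqref{logs}, for large $C$, $P-p$ lies between $0$ and $\min\{\varpi(|x|),\varpi(e^{-\sigma})\}$ in $Z$. This proves \eqref{mod}.

To check the two-point bound, take two points at a small distance $r=|x-\tilde x|+|t-\tilde t|^{1/p}$, and let $\sigma$ correspond to the earlier time. If $r\ge e^{-\sigma}\sigma^{-\gamma_1}$, the bound $0\le P-p\le\varpi(e^{-\sigma})$ suffices, after enlarging $C$. Otherwise use $|\nabla_xP|\le e^\sigma\sigma^\gamma$ and $|P_t|\le e^{p\sigma}\sigma^\gamma$. For large $\gamma_1$ they bound the difference by $1/\ln\frac1r$.

\emph{Double phase.} Here $p\ge2$. Take $\alpha=\min\{p-2,\ d(q-2)/p\}$ and
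$$a=(\K-1)|\nabla_xw|^{p-q}.$$
Then $w$ is a supersolution of \eqref{dp} in $\{\rho<1\}$. By \eqref{Kb} and \eqref{logs},
$$a\le N^\gamma|x|^{q-p}\,\Phi^{p-q}\max\{H^{(p-d)/d},H^{-1}\}.$$
The factor depending on $\Phi$ is a maximum of two powers of $\Phi$. So it is largest at an endpoint of $[\delta/8,\Phi(3/2)]$, and is bounded by $N^\gamma\max\{\sigma^{\alpha(p-d)/d},\sigma^{q-2-\alpha}\}$. By the choice of $\alpha$,
$$\alpha(p-d)/d\le q-2-\alpha=\kappa_*(q-p).$$
Hence \eqref{osca} holds for every $\kappa>\kappa_*$.

\subsection{The solution}

Let $\A$ be either of the two fields just constructed, with $G=s^P$ or $G=s^p+as^q$. In the first case fix $q>\max\{2,\sup P\}$. Choose a smooth $u_0(x)$, odd in $x_n$, with $0\le u_0\le1$ for $x_n\ge0$ and $u_0=1$ for $x_n\ge e^{-\sigma_1}$. By the theory of monotone operators \cite[Chap.~2]{Li}, the problem
$$\partial_tu_\ve=\dv\big(\A(z,\nabla u_\ve)+\ve|\nabla u_\ve|^{q-2}\nabla u_\ve\big)\quad\text{in }B_1\times(t_1,1),$$
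with initial and boundary data $u_0$, has a unique solution with $\nabla u_\ve\in L^q$. It is odd in $x_n$, and by comparison $0\le u_\ve\le1$ for $x_n>0$.

\emph{The lower bound.} Fix $t_2<0$. The function $w$ is smooth for $t_1\le t\le t_2$, $|x|\le1$. So for some $C_2$, the function $1-w-C_2\ve(t-t_1)$ is a subsolution of the regularized equation in $\{\rho<1\}$. It is negative near $\{\rho=1\}$, where $w>1$. On the initial and lateral boundary parts of $\{\rho<1\}$ it is at most $1=u_0$, because there $x_n>e^{-\sigma_1}$. By comparison it lies below $u_\ve$. Thus any limit $u$ of $u_\ve$ satisfies $u\ge1-b\ge3/4$ where $\rho\le0$. In particular,
\begin{equation}\label{low}
\pm u(x,t)\ge3/4\qquad\text{for }\pm x_n\ge4\sqrt{e^{-2\sigma}+|x'|^2},\quad t<0.
\end{equation}

\emph{Passage to the limit.} Testing with $u_\ve-u_0$ bounds $\iint(G(z,|\nabla u_\ve|)+\ve|\nabla u_\ve|^q)$ uniformly. By the Aubin--Lions lemma, along a subsequence $u_\ve\to u$ a.e., $\nabla u_\ve\rightharpoonup\nabla u$ in $L^p$, and $\A(z,\nabla u_\ve)\rightharpoonup\bar\A$ in $L^{q'}$. The regularizing flux tends to zero in $L^{q'}$. So $u_t=\dv\bar\A$ with data $u_0$. By convexity, $G(z,|\nabla u|)$ and $G^*(z,|\bar\A|)$ are integrable, where $G^*$ is the conjugate function.

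We verify \eqref{ren} with $\bar\A$ by mollifying in $x$, as in \cite{BGS}. Away from the origin, $P$ and $a^{1/(q-p)}$ are locally Lipschitz. Hence, locally,
$$G(x,t,s)\le C\big(1+G(\tilde x,t,s)\big)\qquad\text{for }|x-\tilde x|\le h,\quad s\le C'/h.$$
If $f$ is bounded and $f_h$ is its mollification in $x$, then $|\nabla f_h|\le C'/h$. Jensen's inequality then gives
$$G(z,|\nabla f_h|)\le C\big(1+[G(\cdot,|\nabla f|)]_h\big).$$
Test the equation with $(S'(u_h)\eta)_h$, where $\eta$ is smooth with compact support not containing the origin. The last inequality, used twice, and Vitali's theorem allow us to let $h\to0$. This gives \eqref{ren} with $\bar\A$ away from the origin. The same computation for the difference of two mollifications shows that $u_h$ is a Cauchy family in $C_{\rm loc}(L^2_{\rm loc})$ there.

The origin is removable. Indeed, a cut-off function $\eta_r$ adapted to $B_r\times(-r^p,r^p)$ satisfies $\iint(|\partial_t\eta_r|+G(z,|\nabla\eta_r|))\le r^{n-o(1)}$. Since $u$ is bounded, its continuity in $L^2_{\rm loc}$ also extends across the origin.

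Finally, compare \eqref{ren} for $S(u)=u^2$ with the corresponding identity for $u_\ve$. For smooth compactly supported $\eta\ge0$ we get
$$\limsup_{\ve\to0}\iint\A(z,\nabla u_\ve)\cdot\nabla u_\ve\,\eta\le\iint\bar\A\cdot\nabla u\,\eta.$$
By monotonicity, $(\bar\A-\A(z,\xi))\cdot(\nabla u-\xi)\ge0$ a.e., for all $\xi\in\mathbb R^n$. Letting $\xi\to\nabla u(z)$ from every direction gives $\bar\A=\A(z,\nabla u)$.

So $u$ is a bounded weak solution in $B_1\times(t_1,1)$. By \eqref{low}, $\osc_{Q_r}u\ge3/2$ for all small $r$, and \eqref{jump} follows from continuity in $L^2_{\rm loc}$. This proves Theorem \ref{T1}(iii) and completes the proof of Theorem \ref{T2}. \qed

\end{document}
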